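\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Def}{Definition}
\newtheorem{rk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1:}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{A geometric control condition for subelliptic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed Riemannian manifold, the heat equation can be driven to zero from any open set, in any time $T$, at cost $e^{C/T}$. This fails for the Grushin and Heisenberg operators. We show that, for real-analytic H\"ormander vector fields on a closed manifold, the property is governed by the abnormal extremals. Under a constant rank assumption these curves foliate the characteristic set. The Lebeau--Robbiano spectral inequality and the bound $e^{C/T}$ then hold if every leaf meets the control region, and only if every leaf meets its closure. Each implication has a version for arbitrary analytic structures, of any step. In particular, some nowhere Riemannian structures of arbitrarily large step are null controllable from every open set in every time, while an analytic contact structure needs a positive time from every non-dense open set. The sufficient condition also gives Lipschitz stability for an inverse source problem.
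\end{abstract}

\section{Introduction}

\subsection{Main results}

Beauchard, Cannarsa and Yamamoto \cite{BCY} proposed Grushin-type equations as a test case for a theory of control and inverse problems for subelliptic heat equations. Here we consider the general equation, assuming that its coefficients are analytic.

Let $M$ be a compact connected real-analytic manifold without boundary, of dimension $n\geq2$, with a positive analytic density $\mu$. Let $X_1,\dots,X_m$ be real-analytic vector fields whose iterated brackets span every tangent space. The \emph{step} is the least bracket length that suffices at all points. We study
\begin{equation}\label{heat}
\partial_tu+Lu=g\ \text{ in }(0,T)\times M,\qquad u(0)=u_0,\qquad L:=\sum_{j=1}^mX_j^*X_j .
\end{equation}
The operator $L$ is self-adjoint in $L^2(M,\mu)$, with compact resolvent. We write $E_\lambda$ for the span of its eigenfunctions with eigenvalue at most $\lambda$. Throughout, $\omega$ is a nonempty open subset of $M$. We ask two questions.
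\begin{itemize}
\item \underline{Null controllability}: from which sets $\omega$ can \eqref{heat} be controlled as fast as a Riemannian heat equation?
\item \underline{Inverse source problem}: when $g=R(t)f(x)$, from which sets $\omega$ can $f$ be recovered stably in an arbitrarily short time?
\end{itemize}

\subsubsection{The geometric control condition}

Let $\pi:T^*M\to M$ be the projection, and set
$$a_j(x,\xi):=\xi(X_j(x)),\qquad a:=(a_1,\dots,a_m),\qquad \Sigma:=\{a=0\}\setminus 0 .$$
We denote by $H_Y$ the Hamiltonian vector field of a function $Y$ on $T^*M$.

\begin{Def}[Abnormal extremals]
An \emph{abnormal extremal} is a Lipschitz curve $\gamma$ contained in $\Sigma$, possibly constant, such that $\dot\gamma=\sum_jc_j(t)H_{a_j}(\gamma)$ with $c$ bounded. Its length is the infimum of $\int|c|\,dt$. For $\rho\in\Sigma$, let $\ell(\rho,\omega)\in[0,+\infty]$ be the infimum of the lengths of the abnormal extremals joining $\rho$ to $\pi^{-1}(\overline\omega)$. We set $\ell(\omega):=\sup_{\rho\in\Sigma}\ell(\rho,\omega)$, and $\ell(\omega):=0$ if $\Sigma$ is empty.
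\end{Def}

Let $Y$ be a real-valued analytic function on an open subset of $T^*M\setminus0$. We write $Y\in\I$ if $Y$ is locally of the form $\sum_jb_ja_j$ with analytic $b_j$. We say that $Y$ \emph{normalizes} $\I$ if $\{Y,a_j\}\in\I$ for every $j$. A \emph{characteristic Hamiltonian} is a function $Y\in\I$ that normalizes $\I$. Its flow preserves $\Sigma$, and its trajectories in $\Sigma$ are abnormal extremals.

\begin{Def}[Geometric control condition]
The set $\omega$ satisfies \emph{(GCC)} if every point of $\Sigma$ is joined to $\pi^{-1}(\omega)$ by finitely many consecutive trajectories of characteristic Hamiltonians.
\end{Def}

The structure is called \emph{regular} if $\Sigma$ is a submanifold whose conormal spaces are spanned by the $da_j$, and if the Goh matrix $(\{a_i,a_j\})_{i,j}$ has locally constant rank on $\Sigma$. The first requirement is automatic when the $X_j$ span a distribution of constant rank.

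\begin{Prop}\label{P:leaves}
For a regular structure, the kernel of the symplectic form restricted to $\Sigma$ defines a foliation of $\Sigma$. Every abnormal extremal stays in one leaf, and \emph{(GCC)} holds if and only if every leaf meets $\pi^{-1}(\omega)$.
\end{Prop}

\subsubsection{Observability and null controllability}

\begin{Def}[Cost]
Let $C_T(\omega)\in(0,+\infty]$ be the best constant in
$$\|e^{-TL}u_0\|^2\leq C_T(\omega)^2\int_0^T\|e^{-tL}u_0\|_{L^2(\omega)}^2\,dt,\qquad u_0\in L^2(M).$$
\end{Def}

By duality, $C_T(\omega)$ is finite if and only if \eqref{heat} is \emph{null controllable from $\omega$ in time $T$}, that is, for every $u_0$ some $g\in L^2((0,T)\times\omega)$ gives $u(T)=0$. It is then the norm of the optimal control operator.

The first two theorems require no regularity of $\Sigma$ and no bound on the step.

\begin{thm}\label{T:suff}
If $\omega$ satisfies \emph{(GCC)}, there is $C>0$ such that
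\begin{equation}\label{LR}
\|u\|\leq Ce^{C\sqrt\lambda}\|u\|_{L^2(\omega)},\qquad \lambda\geq0,\ u\in E_\lambda,
\end{equation}
and
\begin{equation}\label{cost}
C_T(\omega)\leq Ce^{C/T},\qquad T>0 .
\end{equation}
In particular, \eqref{heat} is null controllable from $\omega$ in every time.
\end{thm}

\begin{thm}\label{T:nec}
For every $\omega$,
$$\liminf_{T\to0}\,T\log C_T(\omega)\geq\frac{\ell(\omega)^2}{4}.$$
Hence \eqref{LR} and \eqref{cost} fail if some point of $\Sigma$ cannot be joined to $\pi^{-1}(\overline\omega)$ by an abnormal extremal.
\end{thm}

For regular structures the two conditions agree, up to closure.

\begin{Cor}\label{C:iff}
For a regular structure, each of the following statements implies the next.
\begin{enumerate}
\item Every leaf of $\Sigma$ meets $\pi^{-1}(\omega)$.
\item The spectral inequality \eqref{LR} holds.
\item The cost satisfies \eqref{cost}.
\item Every leaf of $\Sigma$ meets $\pi^{-1}(\overline\omega)$.
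\end{enumerate}
Thus, if one of them holds for all open neighbourhoods $\omega$ of a given nonempty compact set, they all do.
\end{Cor}

When a leaf is a single point, controllability itself is lost. We call $\rho\in\Sigma$ \emph{nondegenerate} if there are functions $g_1,\dots,g_r$ among the $a_j$ such that $\det(\{g_i,g_j\})(\rho)\neq0$ and, near $\rho$, every $a_j$ is a combination of them with analytic coefficients.

\begin{thm}\label{T:sympl}
If some nondegenerate $\rho\in\Sigma$ satisfies $\pi(\rho)\notin\overline\omega$, then \eqref{heat} is not null controllable from $\omega$ for small $T$.
\end{thm}

\begin{Cor}\label{C:ex}
\begin{enumerate}
\item Assume that the $X_j$ span a distribution of constant rank $r<n$, and that the Goh matrix has constant rank $q$ on $\Sigma$.
\begin{itemize}
\item If $q=r$, as for contact structures, null controllability in every time requires $\omega$ to be dense.
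\item If $q<r$, as for every structure of rank three and step two, it holds from some open sets whose closures have arbitrarily small measure.
\end{itemize}
\item There are compact homogeneous spaces with nowhere Riemannian structures, of arbitrarily large step, for which \eqref{LR} and \eqref{cost} hold for every $\omega$.
\end{enumerate}
\end{Cor}

\begin{rk}
Let $L=-\partial_x^2-\partial_z^2-(\sin x)^{2k}\partial_y^2$ on $\mathbb T^3$, with $k\in\mathbb N^*$. Abnormal extremals keep $x\in\{0,\pi\}$ and $y$ fixed, and the symbol of $\partial_z$ is a characteristic Hamiltonian. So, for every $k$, \eqref{cost} holds if all the circles $\{x=x_0,\ y=y_0\}$ with $\sin x_0=0$ meet $\omega$. It fails if one of them misses $\overline\omega$.
\end{rk}

\subsubsection{Inverse source problem}

The measurements are those of \cite{BCY}.

\begin{thm}\label{T:inv}
Assume \emph{(GCC)}. Let $0\leq T_0<T_1\leq T$, and let $R\in C^1([0,T])$ satisfy $R(T_1)\neq0$. There is $C>0$ such that, for all $f,u_0\in L^2(M)$, the solution of \eqref{heat} with $g=R(t)f$ satisfies
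$$\|f\|^2\leq C\Big(\int_{T_0}^{T_1}\|\partial_tu(t)\|^2_{L^2(\omega)}dt+\|Lu(T_1)\|^2\Big).$$
\end{thm}

\begin{rk}
We do not treat boundaries or non-analytic coefficients. For non-regular structures a gap may remain between Theorems \ref{T:suff} and \ref{T:nec}. Theorem \ref{T:nec} concerns the cost: outside the setting of Theorem \ref{T:sympl}, we do not claim that a leaf missing $\overline\omega$ forces a positive minimal time.
\end{rk}

\subsection{Motivation and bibliographical comments}

In the Riemannian case $\Sigma$ is empty, and Theorem \ref{T:suff} goes back to Lebeau and Robbiano \cite{LR}. For the Grushin operator $-\partial_x^2-|x|^{2\gamma}\partial_y^2$, controlled from a strip away from $x=0$, null controllability holds in every time if $\gamma<1$, only in large time if $\gamma=1$, and never if $\gamma>1$ \cite{BCG}. The positive results were carried over to higher dimension in \cite{BCY}. Further obstructions and minimal times were found for Grushin operators \cite{Koenig,BDE,DKR}, for the Heisenberg group \cite{BC}, and for almost-Riemannian surfaces \cite{BHT2}. In the Grushin and Heisenberg models every abnormal extremal is constant, so the mechanism studied here does not appear.

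The closest general result is due to Laurent and L\'eautaud \cite{LL}. In our setting they prove \eqref{LR} for single eigenfunctions and every $\omega$, with $\lambda^{k/2}$ in place of $\sqrt\lambda$, where $k$ is the step. Their exponent is sharp for Grushin operators, and for $k\geq2$ it is too large to yield null controllability. The lack of a general theory is noted in \cite{Let1,Van}. Theorem \ref{T:suff} brings the exponent down to $1/2$ under (GCC). Its simplest case, a product controlled through a Riemannian factor, follows from the tensor product argument of \cite{Mil05}. Lower bounds like that of Theorem \ref{T:nec}, with the ordinary distance to $\omega$ instead of $\ell$, were proved by Miller \cite{Mil04} in the Riemannian case and by Boulard, Hayat and Tr\'elat \cite{BHT1} on metric measure spaces. The name (GCC) is borrowed from the wave equation \cite{BLR}.

Our proofs use the following earlier ideas.
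\begin{itemize}
\item Analytic singularities of operators with double characteristics propagate along the leaves of $\Sigma$ \cite{GSS,Sj83}, and analytic hypoellipticity holds when $\Sigma$ is symplectic \cite{Tre,Tar}. Theorems \ref{T:suff} and \ref{T:sympl} rest on quantitative counterparts of these facts.
\item Singularities of subelliptic waves can travel along abnormal extremals \cite{Mel,Let2}. This suggests Theorem \ref{T:nec}.
\item The FBI transform with deformed weights is Sj\"ostrand's method \cite{Sj82,Sj83}. Propositions \ref{P:chart} and \ref{P:mult} are variants of standard results \cite{Sj82,Mar}.
\item Lower bounds for eigenfunctions are derived from complex growth bounds, as in \cite{DF}.
\end{itemize}
The central new estimate is Proposition \ref{P:growth}. An element of $E_\lambda$ may oscillate at frequencies as large as $\lambda^{k/2}$. Nevertheless, it grows at most like $e^{C\sqrt\lambda}$ along the complexified flow of a characteristic Hamiltonian, uniformly in the frequency.

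\subsection{Structure of the article}

Section \ref{S:pre} collects preliminary facts, and Section \ref{S:weight} contains the weighted inequalities. Theorem \ref{T:suff} is proved in Section \ref{S:suff}, and Theorems \ref{T:nec} and \ref{T:sympl} in Section \ref{S:nec}. Section \ref{S:app} treats the corollaries and the inverse problem. Two facts on the FBI transform are proved in the appendix.

\subsection{Notation}

We write $\|\cdot\|$ for the norm of $L^2(M)$, and $\|v\|_1^2:=\|v\|^2+\sum_j\|X_jv\|^2$. Functions on $M$ may be complex-valued. For $w\in\C^n$, $w^2:=\sum_kw_k^2$. In coordinates, $H_Y=(\partial_\xi Y,-\partial_xY)$ and $\{Y,b\}=H_Yb$. Analytic functions are identified with their holomorphic extensions. The positive constants $C,c,\beta$ may change from line to line. They never depend on $h$, on $\lambda$, or on the function being estimated.

\section{Preliminaries}\label{S:pre}

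\subsection{Spectral subspaces}

H\"ormander's subelliptic estimates \cite{Ho67} (see also \cite{LL}) give, for every $N$,
\begin{equation}\label{sob}
\|u\|_{H^N(M)}\leq C_N\lambda^{C_N}\|u\|\quad(u\in E_\lambda),\qquad\dim E_\lambda\leq C\lambda^C,\qquad\lambda\geq1 .
\end{equation}
We also use the Lebeau--Robbiano argument in the form proved by Miller \cite{Mil10}: for a nonnegative self-adjoint operator, \eqref{LR} implies \eqref{cost}, with another constant.

\subsection{The leaves of a regular structure}

\pf{Proposition \ref{P:leaves}}
Near a point of $\Sigma$, choose $g_1,\dots,g_r$ among the $a_j$ whose differentials form a basis of the conormal space. An analytic function belongs to $\I$ if and only if it vanishes on $\Sigma$. The matrix $G=(\{g_i,g_j\})$ has constant rank on $\Sigma$.

A vector $\sum_ic_iH_{g_i}$ is tangent to $\Sigma$ exactly when $Gc=0$. These vectors form the kernel of the restricted symplectic form. That form is closed and has constant rank, so its kernel is integrable. Abnormal extremals are tangent to the kernel, hence stay in one leaf.

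Take an analytic basis $c^1,\dots,c^d$ of $\ker G$ on $\Sigma$, extend it analytically, and put $Y_k=\sum_ic^k_ig_i$. Each $\{Y_k,a_j\}$ vanishes on $\Sigma$, so $Y_k$ is a characteristic Hamiltonian. The fields $H_{Y_k}$ span the tangent spaces to the leaves. Therefore flows of this kind connect any two points of a leaf.\fin

\subsection{The FBI transform}

Fix an analytic chart and a real smooth cut-off function $\chi$ supported in it. For $h>0$ and $z\in\C^n$, set
$$\F v(z)=\F_hv(z):=\int e^{-(z-y)^2/2h}\chi(y)v(y)\,dy .$$
Let $Z(y,\eta):=y-i\eta$. We identify a real covector $(x,\xi)$ with the point $z=Z(x,\xi)$, and we only work over points $x$ near which $\chi=1$. Put
$$\Phi_0(z):=\tfrac12|\im z|^2,\qquad\A v(z):=|\F v(z)|\,e^{-\Phi_0(z)/h}.$$
The kernel has modulus $e^{(\Phi_0(z)-|x-y|^2/2)/h}$. So, for any open set $O\subset M$,
\begin{equation}\label{triv}
\A v\leq C\|v\|,\qquad\A v\leq C\big(\|v\|_{L^2(O)}+e^{-c/h}\|v\|\big)\ \text{ over compact subsets of }O .
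\end{equation}
For smooth $v$ we have the inversion formula (see \cite[Section 9.6]{Ho1})
\begin{equation}\label{inv}
\begin{gathered}
\chi v(x)=\int_0^\infty U(x,s)\,ds,\\
U(x,s):=\frac{s^{n-1}e^{-s/2}}{2(2\pi)^n}\int_{|\xi|=1}\big(1-is^{-1}\xi\cdot\partial_z\big)\F_{1/s}v(x-i\xi)\,d\xi .
\end{gathered}
\end{equation}
On a Fourier mode $e^{i\eta\cdot x}$, it reduces to the Gaussian integral through the degree one substitution $s\xi\mapsto(s\xi-\eta)/\sqrt s$.

\begin{Prop}\label{P:chart}
Let $\A$ and $\widetilde\A$ be defined near a covector $\rho_0$ by two charts and cut-off functions. For every neighbourhood $V$ of $\rho_0$ there is a neighbourhood $V'\subset V$ such that
$$\sup_{V'}\widetilde\A v\leq Ch^{-C}\big(\|\A v\|_{L^2(V)}+e^{-c/h}\|v\|\big),\qquad 0<h\leq1,\ v\in L^2(M).$$
\end{Prop}

The proof is in the appendix.

\subsection{Weights and complex flows}

Given a ball $B'\subset\C^n$ and a real smooth function $\Psi$ on $\overline{B'}$, set
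$$\langle F,G\rangle_\Psi:=\int_{B'}F\overline G\,e^{-2\Psi/h},\qquad\rho_\Psi(z):=(z+2\partial_z\Psi,\,-2i\partial_z\Psi)\in\C^{2n}.$$
Then $Z(\rho_\Psi(z))=z$ and $\rho_{\Phi_0}(x-i\xi)=(x,\xi)$. For a real function $\phi$ and $\rho=(x,\xi)$,
\begin{equation}\label{lin}
\rho_{\Phi_0-\theta\phi}(x-i\xi)=\rho-\theta\nabla\phi(\rho)-i\theta H_\phi(\rho).
\end{equation}
If $F$ is holomorphic, the mean value inequality on balls of radius $ch$ gives, on compact subsets of $B'$,
\begin{equation}\label{mean}
|F(z)|\,e^{-\Psi(z)/h}\leq Ch^{-n}\|F\|_\Psi,\qquad0<h\leq1 ,
\end{equation}
where $C$ depends on $\Psi$ only through $\sup|\nabla\Psi|$.

\begin{Prop}\label{P:HJ}
Let $Y$ be real-valued and analytic near $\rho_0$. For small real $\theta$ and $z$ near $Z(\rho_0)$, let $\rho(\theta,z)$ be the real point near $\rho_0$ such that $Z(\exp(-i\theta H_Y)\rho(\theta,z))=z$. There is a smooth family of weights $\Phi_\theta$, equal to $\Phi_0$ at $\theta=0$, such that
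\begin{equation}\label{HJ}
\rho_{\Phi_\theta}(z)=\exp(-i\theta H_Y)\rho(\theta,z),\qquad\partial_\theta\Phi_\theta(z)=-Y(\rho(\theta,z)).
\end{equation}
Moreover:
\begin{enumerate}
\item For real $\rho$ near $\rho_0$ and $z(t):=Z(\exp(tH_Y)\rho)$, the function $t\mapsto\Phi_{-\im t}(z(t))$ is harmonic in a fixed disc centred at $0\in\C$.
\item If $Y$ normalizes $\I$, then $a(\rho_{\Phi_\theta}(z))=A(\theta,z)\,a(\rho(\theta,z))$ for a smooth matrix $A$ with $A(0,z)=\mathrm{Id}$.
\end{enumerate}
\end{Prop}

\pf{Proposition \ref{P:HJ}}
The point $\rho(\theta,z)$ is given by the implicit function theorem. Solve
$$\partial_\theta\Phi+\re Y(z+\sigma,-i\sigma)=0,\qquad\sigma=2\partial_z\Phi,\qquad\Phi|_{\theta=0}=\Phi_0,$$
by the method of characteristics. Since $d_z\Phi=\re(\sigma\cdot dz)$, the characteristic system is $\dot z=\partial_yY-i\partial_\eta Y$, $\dot\sigma=-\partial_yY$. In the variables $(y,\eta)=(z+\sigma,-i\sigma)$ this is the flow of $-iH_Y$. That flow conserves $Y$, which is real at real points. This gives \eqref{HJ}.

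For statement 1, write $\exp(tH_Y)\rho=(y(t),\eta(t))$ and $t=s-i\theta$. Then $\rho(\theta,z(t))=\exp(sH_Y)\rho$. By \eqref{HJ}, the differential of our function is
$$\re\big(i\eta(t)\cdot z'(t)\,dt\big)+Y(\rho)\,d\im t ,$$
which is the real part of a holomorphic form. For statement 2, the relations $\{Y,a_j\}\in\I$ say that $a$ solves a linear differential system along the complex flow of $H_Y$.\fin

\section{Weighted inequalities}\label{S:weight}

Let $B\Subset B'$ be balls of $\C^n$, with $\chi=1$ near $\re\overline{B'}$.

\begin{Prop}\label{P:mult}
Let $P=\sum_{|\alpha|\leq2}c_\alpha(y,h)(-ih\partial_y)^\alpha$, with $c_\alpha$ analytic in $y$ and polynomial in $h$, and let $q(y,\eta):=\sum_\alpha c_\alpha(y,0)\eta^\alpha$. There are $\delta,h_0,C>0$ with the following property. If $\|\Psi-\Phi_0\|_{C^2(B')}\leq\delta$ and $h\leq h_0$, then
$$\big|\langle\zeta\,\F Pv,G\rangle_\Psi-\langle\zeta\,q(\rho_\Psi)\F v,G\rangle_\Psi\big|\leq Ch\|\zeta\|_{C^1}\big(\|\F v\|_\Psi+\|v\|\big)\|G\|_\Psi$$
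for all $\zeta\in C^1_c(B)$, $v\in C^\infty(M)$, and $G$ holomorphic in $B'$.
\end{Prop}

The proof is in the appendix. We fix $\delta$ and $h_0$ suitable for the operators $hX_j$, $hX_j^*$ and $h^2L$, whose symbols $q$ are $ia_j$, $-ia_j$ and $a\cdot a$.

Applied directly to $h^2L$, the proposition leaves an error of size $1/h$ in $L$. Applying it to one factor at a time, we obtain an error that is independent of $h$.

\begin{Prop}\label{P:coer}
Let $\zeta\in C_c^\infty(B;[0,1])$, $\|\Psi-\Phi_0\|_{C^2(B')}\leq\delta$ and $h\leq h_0$. Assume that
\begin{itemize}
\item $\Psi\geq\Phi_0$ on $B'\setminus\{\zeta=1\}$;
\item $a(\rho_\Psi)=Aa^0$ on $B$, where $a^0$ is $\R^m$-valued and the matrix $A$ satisfies $\|A-\mathrm{Id}\|_{C^1(B)}\leq1/10$.
\end{itemize}
Then, with $C$ independent of $\Psi$, every $v\in C^\infty(M)$ satisfies
$$\frac14\sum_j\|\F X_jv\|_\Psi^2\leq\re\langle\zeta\,\F Lv,\F v\rangle_\Psi+C\big(\|\F v\|_\Psi^2+\|v\|_1^2\big).$$
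\end{Prop}

\pf{Proposition \ref{P:coer}}
Write $F=\F v$, $F_j=\F X_jv$, $\alpha=a(\rho_\Psi)$, and
$$\mathcal R:=\big(\|F\|_\Psi+\|v\|\big)\sum_j\big(\|F_j\|_\Psi+\|X_jv\|\big).$$
As $a^0$ is real, $\overline\alpha=S\alpha$ with $S=\overline AA^{-1}$. This matrix is bounded in $C^1$, and $|S-\mathrm{Id}|\leq1/2$.

We apply Proposition \ref{P:mult} twice. First we take $P=hX_j^*$ acting on $X_jv$, with $G=F$. Then we take $P=hX_l$ acting on $v$, with $G=F_j$ and the multiplier $\zeta S_{jl}$. This gives
\begin{align*}
\langle\zeta\,\F Lv,F\rangle_\Psi
&=\frac1h\sum_j\langle\zeta F_j,\,i\overline{\alpha_j}F\rangle_\Psi+O(\mathcal R)
=\frac1h\sum_{j,l}\langle\zeta F_j,\,S_{jl}\,i\alpha_lF\rangle_\Psi+O(\mathcal R)\\
&=\sum_{j,l}\langle\zeta F_j,\,S_{jl}F_l\rangle_\Psi+O(\mathcal R).
\end{align*}
The real part of the last sum is at least $\frac12\sum_j\langle\zeta F_j,F_j\rangle_\Psi$. By \eqref{triv} and the first assumption,
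$$\langle\zeta F_j,F_j\rangle_\Psi\geq\|F_j\|^2_\Psi-C\|X_jv\|^2 .$$
Young's inequality applied to $\mathcal R$ completes the proof.\fin

\section{The spectral inequality}\label{S:suff}

\subsection{Growth along complex flows}

\begin{Prop}\label{P:growth}
Let $Y$ be a characteristic Hamiltonian near $\rho_0$, and let $\Phi_\theta$ be as in Proposition \ref{P:HJ}. There are $\theta_0>0$ and a neighbourhood of $Z(\rho_0)$ in which
$$|\F u(z)|\leq Ch^{-n}e^{C\sqrt\lambda}\,e^{\Phi_\theta(z)/h}\|u\|$$
for all $|\theta|\leq\theta_0$, $0<h\leq1$, $\lambda\geq1$ and $u\in E_\lambda$.
\end{Prop}

\pf{Proposition \ref{P:growth}}
Choose small balls $B\Subset B'$ centred at $Z(\rho_0)$. Take $\zeta_0,\zeta\in C_c^\infty(B;[0,1])$ with $\zeta_0=1$ near the centre and $\zeta=1$ on $\supp\zeta_0$. Set
$$\Psi_\theta(z):=\Phi_{\theta\zeta_0(z)}(z).$$
The estimate is trivial for $h\geq h_0$, so we assume $h\leq h_0$.

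\step{Step 1: Proposition \ref{P:coer} applies to $\Psi_\theta$ for small $|\theta|$.}
We have $\Psi_\theta=\Phi_0$ outside $\supp\zeta_0$, and $\|\Psi_\theta-\Phi_0\|_{C^2}=O(|\theta|)$. Write $\rho=\rho(\theta\zeta_0(z),z)$ and $Y=\sum_jb_ja_j$. By \eqref{HJ},
$$\partial_z\Psi_\theta=(\partial_z\Phi_\vartheta)\big|_{\vartheta=\theta\zeta_0(z)}-\theta\,Y(\rho)\,\partial_z\zeta_0,\qquad\partial_\theta\Psi_\theta=-\zeta_0Y(\rho).$$
So $\rho_{\Psi_\theta}(z)$ differs from $\exp(-i\theta\zeta_0(z)H_Y)\rho$ by $\theta\sum_jb_j(\rho)a_j(\rho)$ times a smooth vector. Taylor's formula and statement 2 of Proposition \ref{P:HJ} give
$$a(\rho_{\Psi_\theta})=A\,a(\rho),\qquad\|A-\mathrm{Id}\|_{C^1}=O(|\theta|),$$
and $a(\rho)$ is real. This proves the claim. Inverting $A$, we also obtain
\begin{equation}\label{dtheta}
\partial_\theta\Psi_\theta=\sum_js_j\,a_j(\rho_{\Psi_\theta}),\qquad s_j\text{ bounded in }C^1_c(B).
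\end{equation}

\step{Step 2: Eigenfunctions.}
Let $\varphi$ be a normalized eigenfunction with eigenvalue at most $\lambda$, and put $N(\theta):=1+\|\F\varphi\|^2_{\Psi_\theta}$. Proposition \ref{P:coer} yields
$$\sum_j\|\F X_j\varphi\|_{\Psi_\theta}^2\leq C\lambda N(\theta).$$
By \eqref{dtheta} and Proposition \ref{P:mult} for $P=hX_j$,
$$|N'(\theta)|=\frac2h\big|\langle(\partial_\theta\Psi_\theta)\F\varphi,\F\varphi\rangle_{\Psi_\theta}\big|
\leq C\sum_j\|\F X_j\varphi\|_{\Psi_\theta}\|\F\varphi\|_{\Psi_\theta}+CN(\theta).$$
Hence $|N'|\leq C\sqrt\lambda\,N$. Since $N(0)\leq C$, we get $N(\theta)\leq Ce^{C\sqrt\lambda}$. Near the centre $\Psi_\theta=\Phi_\theta$, so \eqref{mean} gives the estimate for $\varphi$.

\step{Step 3: Conclusion.}
Expand $u$ in an orthonormal basis of eigenfunctions. This costs a factor $(\dim E_\lambda)^{1/2}$, which is absorbed in $e^{C\sqrt\lambda}$ by \eqref{sob}.\fin

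\subsection{Propagation of smallness in phase space}

In the rest of this section, we consider triples $(\lambda,u,\varepsilon)$ such that
\begin{equation}\label{triple}
\lambda\geq1,\qquad u\in E_\lambda,\qquad\|u\|=1,\qquad0<\varepsilon\leq1,\qquad\|u\|_{L^2(\omega)}\leq\varepsilon .
\end{equation}
We call a nonzero covector \emph{controlled} if it has a neighbourhood in which
\begin{equation}\label{ctrl}
\A u\leq Ch^{-C}e^{C\sqrt\lambda}\big(\varepsilon^\beta+e^{-c/h}\big)
\end{equation}
for all $0<h\leq1$ and all such triples. The controlled covectors form an open set. By Proposition \ref{P:chart}, this set does not depend on the chart.

\begin{Prop}\label{P:all}
Under \emph{(GCC)}, every nonzero covector is controlled.
\end{Prop}

\pf{Proposition \ref{P:all}}
Covectors over $\omega$ are controlled, by \eqref{triv}. Outside $\Sigma$, the constant $Y=1=\sum_j(a_j/|a|^2)a_j$ is a characteristic Hamiltonian, with $\Phi_\theta=\Phi_0-\theta$. So Proposition \ref{P:growth} shows that nonzero covectors outside $\Sigma$ are controlled. It remains to prove that the property propagates along the flow of a characteristic Hamiltonian $Y$.

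Let $\rho_0$ lie in the domain of $Y$. By Propositions \ref{P:HJ} and \ref{P:growth}, there are $t_0>0$ and an open neighbourhood $V$ of $\rho_0$ such that, for $\rho\in V$, the function
$$S(t):=\log|\F u(z(t))|-\frac1h\Phi_{-\im t}(z(t)),\qquad z(t)=Z(\exp(tH_Y)\rho),$$
is subharmonic in the disc $|t|<2t_0$. In this disc $e^S\leq Ch^{-n}e^{C\sqrt\lambda}$. For real $t$, we have $e^{S(t)}=\A u(\exp(tH_Y)\rho)$.

Suppose that $\rho_1\in V$ is controlled. For all $\rho$ near $\rho_1$, the right-hand side of \eqref{ctrl} bounds $e^S$ on a fixed real interval around $0$. Apply the two-constants theorem in the disc slit along this interval. It gives a bound of the same form for $|t|\leq t_0$, with smaller $\beta$ and $c$. Therefore $\exp(tH_Y)\rho_1$ is controlled for all real $|t|\leq t_0$.

Since $t_0$ does not depend on $\rho_1$, the controlled points of a trajectory form an open and closed subset of it. Condition (GCC) now gives the result.\fin

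\subsection{Proof of Theorem \ref{T:suff}}

It suffices to prove \eqref{LR} for $\lambda\geq1$. Let $(\lambda,u,\varepsilon)$ satisfy \eqref{triple}.

\step{Step 1: Estimate near the unit cosphere.}
Fix $x_0\in M$ and a chart around it. By Proposition \ref{P:all} and compactness, \eqref{ctrl} holds for $|\re z-x_0|\leq2r$ and $\big||\im z|-1\big|\leq2r$, for some $r\in(0,1/4]$.

On this set, integration by parts against $e^{-i\xi\cdot y/h}$ also gives $\A u\leq C_Nh^{N/2}\|u\|_{H^N}$. Take the geometric mean of the two bounds for a large $N$, and use \eqref{sob}. Then apply Cauchy's inequality on balls of radius $rh$. On the same set with $r$ in place of $2r$, we obtain
\begin{equation}\label{cos}
\big(|\F u|+h|\partial_z\F u|\big)e^{-\Phi_0/h}\leq Ch^{n+1}e^{C\sqrt\lambda}\big(\varepsilon^\beta+e^{-c/h}\big).
\end{equation}
We fix this $c$ and decrease $r$ so that $2r\leq c$.

\step{Step 2: Near $x_0$, the function $u$ is close to a holomorphic function.}
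Let $x\in\C^n$ with $|x-x_0|\leq r$. For real $|\xi|=1$, we have $\Phi_0(x-i\xi)\leq\frac12+2|\im x|$. The function $U$ of \eqref{inv}, with $v=u$, is holomorphic in $x$. It is bounded by $C$ for $s\leq1$, and by \eqref{cos}
$$|U(x,s)|\leq Cs^{-2}e^{C\sqrt\lambda}\big(\varepsilon^\beta+e^{-cs}\big)e^{2s|\im x|},\qquad s\geq1 .$$
Put $s_1:=1+\frac\beta c\log\frac1\varepsilon$ and $u^\flat:=\int_0^{s_1}U(\cdot,s)\,ds$. We have $\varepsilon^\beta\leq e^ce^{-cs}$ for $s\leq s_1$, and $e^{-cs}\leq\varepsilon^\beta$ for $s\geq s_1$. Consequently,
\begin{equation}\label{split}
\begin{aligned}
|u^\flat(x)|&\leq Ce^{C\sqrt\lambda}&&\text{for complex }x\text{ with }|x-x_0|\leq r,\\
|u(x)-u^\flat(x)|&\leq Ce^{C\sqrt\lambda}\varepsilon^\beta&&\text{for real }x\text{ with }|x-x_0|\leq r .
\end{aligned}
\end{equation}

\step{Step 3: Propagation in $M$.}
Call a point of $M$ \emph{good} if it has a neighbourhood $O$ such that $\|u\|_{L^2(O)}\leq Ce^{C\sqrt\lambda}\varepsilon^\beta$ for all triples \eqref{triple}. The good points form an open set that contains $\omega$.

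Let $x_0$ be a limit of good points. The last inequality then holds for some real ball $O\subset B(x_0,r/2)$. By \eqref{split}, it also holds for $u^\flat$ in $O$. We use the classical three-ball inequality for holomorphic functions (see, for instance, \cite{Ves}): for some $\beta'\in(0,1)$,
$$\sup_{x\in\R^n,\,|x-x_0|\leq r/2}|u^\flat|\leq C\|u^\flat\|_{L^2(O)}^{\beta'}\Big(\sup_{x\in\C^n,\,|x-x_0|\leq r}|u^\flat|\Big)^{1-\beta'}.$$
Together with \eqref{split}, it shows that $x_0$ is good.

Since $M$ is connected, every point is good. By compactness, $1=\|u\|\leq Ce^{C\sqrt\lambda}\varepsilon^\beta$. Letting $\varepsilon$ decrease to $\|u\|_{L^2(\omega)}$ gives \eqref{LR}.\fin

\section{Lower bounds for the cost}\label{S:nec}

\subsection{Coherent states}

\begin{Prop}\label{P:test}
Let $\rho_0\in\Sigma$ and $0<h,T\leq1$. Suppose that $\A(e^{-tL}v_0)(\rho_0)\leq\varepsilon$ for all $t\in(0,T)$ and all $v_0$ with $\|v_0\|=1$ that vanish outside $\omega$. Then
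$$C_T(\omega)\geq c\,h^{n/4}e^{-C_1T/h}\varepsilon^{-1},$$
where $c$ and $C_1$ depend only on the structure, the chart and $\rho_0$.
\end{Prop}

\pf{Proposition \ref{P:test}}
Write $\rho_0=(x_0,\xi_0)$ and
$$g_h(y):=\chi(y)\,e^{i\xi_0\cdot(y-x_0)/h-|y-x_0|^2/2h}\,\frac{dy}{d\mu}.$$
Then $\A v(\rho_0)=|(v,g_h)_{L^2(M)}|$. As $e^{-tL}$ is self-adjoint, the assumption means that $\|e^{-tL}g_h\|_{L^2(\omega)}\leq\varepsilon$ on $(0,T)$.

We have $\|g_h\|\geq ch^{n/4}$. Since $a(\rho_0)=0$, we also have $\sum_j\|X_jg_h\|^2\leq C_1h^{-1}\|g_h\|^2$. Jensen's inequality for the spectral measure of $g_h$ gives $\|e^{-TL}g_h\|\geq e^{-C_1T/h}\|g_h\|$. The result follows.\fin

In the next two subsections, $v(t)=e^{-tL}v_0$ with $v_0$ as in this proposition. Thus $\|v(t)\|\leq1$ and $\int_0^1\|v(t)\|_1^2dt\leq2$.

\subsection{Proof of Theorem \ref{T:sympl}}

Let $\rho_0$ be nondegenerate, with $\pi(\rho_0)\notin\overline\omega$, and let $g=(g_1,\dots,g_r)$ be as in the definition.

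\step{Step 1: A normalizing function with a strict minimum at $\rho_0$.}
In a chart, put $W_0:=|\rho-\rho_0|^2$. Define analytic functions $b_i$ near $\rho_0$ by $\sum_ib_i\{g_i,g_j\}=-\{W_0,g_j\}$. They are $O(|\rho-\rho_0|)$. Set
$$W:=W_0+\sum_ib_ig_i+K|g|^2 .$$
Each $\{W,g_j\}$ is a combination of the $g_i$, so $W$ normalizes $\I$. We have $W(\rho_0)=0$, and $W\geq W_0/2$ near $\rho_0$ if $K$ is large.

\step{Step 2: Energy estimate.}
Take small balls $B\Subset B'$ centred at $z_0=Z(\rho_0)$, with $\pi(\overline{B'})\cap\overline\omega=\emptyset$. Take $\zeta\in C_c^\infty(B;[0,1])$ equal to $1$ near $z_0$. Choose $c_0>0$ so small that $Y:=c_0-W\leq-c_0$ on $B'\setminus\{\zeta=1\}$.

The weights of Proposition \ref{P:HJ} satisfy $\Phi_\theta=\Phi_0-\theta Y+O(\theta^2)$. Fix $\theta>0$ so small that $\Psi:=\Phi_\theta$ has the following properties:
\begin{itemize}
\item it satisfies the assumptions of Proposition \ref{P:coer};
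\item $\Psi(z_0)\leq\Phi_0(z_0)-c_0\theta/2$;
\item $\|\F v_0\|_\Psi\leq C$, which is possible because $\A v_0\leq Ce^{-c/h}$ on $B'$.
\end{itemize}
Let $\mathcal E(t):=\langle\zeta\F v(t),\F v(t)\rangle_\Psi$. By \eqref{triv}, $\|\F v\|^2_\Psi\leq\mathcal E+C$. Proposition \ref{P:coer} then gives
$$\mathcal E'=-2\re\langle\zeta\,\F Lv,\F v\rangle_\Psi\leq C\big(\mathcal E+\|v\|_1^2\big).$$
Hence $\mathcal E\leq C$ on $(0,1)$. By \eqref{mean}, $\A v(t)(\rho_0)\leq Ch^{-n}e^{-c_0\theta/2h}$.

Letting $h\to0$ in Proposition \ref{P:test}, we find $C_T(\omega)=+\infty$ for all $T<\min\{1,c_0\theta/2C_1\}$.\fin

\subsection{Proof of Theorem \ref{T:nec}}

Constant solutions show that the lower limit is nonnegative. So it suffices to fix $\rho_0\in\Sigma$ and $0<\ell_0<\ell(\rho_0,\omega)$, and to prove that the lower limit is at least $\ell_0^2/4$. We write $\{\phi,a\}$ for the vector $(\{\phi,a_j\})_j$.

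\step{Step 1: There is a real function $\phi\in C_c^\infty(T^*M\setminus0)$ such that}
\begin{equation}\label{phi}
\phi(\rho_0)\geq\ell_0,\qquad\pi(\supp\phi)\cap\overline\omega=\emptyset,\qquad|\{\phi,a\}|<1\ \text{ on }\Sigma .
\end{equation}
Choose $\ell_0<\ell_1<\ell_2<\ell(\rho_0,\omega)$ and a Riemannian norm $|\cdot|_0$ on the manifold $T^*M$. For $\epsilon>0$, let $d_\epsilon$ be the Riemannian distance on $T^*M$ associated with the dual norm
$$|d\phi|_\epsilon^2:=\frac{|\{\phi,a\}|^2+\epsilon^2|d\phi|_0^2}{1+|a|^2/\epsilon^2}.$$
Consider a curve that starts at $\rho_0$ and has length less than $\ell_2$. Parametrize it by arc length for the metric obtained by dropping the denominator. It is then defined on an interval of length at most $\ell_2$, and
$$\dot\gamma=\sum_jc_jH_{a_j}+\epsilon w,\qquad|c|^2+|w|_0^2\leq1,\qquad\int|a(\gamma)|\,dt\leq\epsilon\ell_2 .$$
The $a_j$ are linear in $\xi$. So, by Gronwall's lemma, these curves stay in a fixed compact subset of $T^*M\setminus0$ when $\epsilon$ is small.

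Suppose that such curves reach $\pi^{-1}(\overline\omega)$ for a sequence $\epsilon\to0$. Along a subsequence, the curves converge uniformly and the controls $c$ converge weakly. The limit is an abnormal extremal of length at most $\ell_2$ that joins $\rho_0$ to $\pi^{-1}(\overline\omega)$, which is impossible.

Thus, for small $\epsilon$, the $d_\epsilon$-ball of centre $\rho_0$ and radius $\ell_2$ is relatively compact in $T^*M\setminus0$ and misses $\pi^{-1}(\overline\omega)$. Take $\ell_0/\ell_1<\kappa_0<1$. Regularizing the $\kappa_0$-Lipschitz function $\kappa_0(\ell_1-d_\epsilon(\rho_0,\cdot))_+$, we obtain a smooth $\phi$ supported in this ball, with $\phi(\rho_0)\geq\ell_0$ and $|d\phi|_\epsilon<1$. On $\Sigma$ we have $|\{\phi,a\}|\leq|d\phi|_\epsilon$, so \eqref{phi} holds.

\step{Step 2: Local weights.}
Cover $\supp\phi$ by finitely many balls $B^0_\nu\Subset B_\nu\Subset B'_\nu$, each in its own chart. We require $\overline{B'_\nu}$ to avoid the zero section and $\pi^{-1}(\overline\omega)$. Let $\zeta_\nu\in C_c^\infty(B_\nu;[0,1])$ equal $1$ near $\overline{B^0_\nu}$.

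For a small fixed $\epsilon_0>0$, choose smooth functions $\psi_\nu$ with values in $[0,\epsilon_0]$ and gradient $O(\epsilon_0)$. We take $\psi_\nu=0$ on $B^0_\nu$, and $\psi_\nu=\epsilon_0$ outside $\{\zeta_\nu=1\}$. Put $\phi_\nu:=\phi-\psi_\nu$. By \eqref{phi} and compactness, there is $\kappa<1$ such that
\begin{equation}\label{kap}
|\{\phi_\nu,a\}|^2\leq\kappa+C|a|^2\quad\text{on }B'_\nu .
\end{equation}
For small $T$, set
$$\tau:=\frac{\ell_0}{2T},\qquad h:=T^{3/2},\qquad\theta:=\tau h,\qquad\Psi_\nu:=\Phi_0-\theta\phi_\nu .$$
As $T\to0$, we have $\theta\to0$ and $\tau\ll1/h\ll\tau^2$.

Let $\alpha:=a(\rho_{\Psi_\nu})$. By \eqref{lin}, $|\im\alpha|\leq\theta|\{\phi_\nu,a\}|+C\theta^2$ and $|a(\rho)|\leq|\re\alpha|+C\theta$. With \eqref{kap}, this gives, for some $\kappa'<1$ and all small $T$,
\begin{equation}\label{rep}
\re(\alpha\cdot\alpha)=|\re\alpha|^2-|\im\alpha|^2\geq-\kappa'\theta^2 .
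\end{equation}

\step{Step 3: Patching the charts.}
Let $\F_\nu$ and $\A_\nu$ be the transforms in the chart of $B'_\nu$, and put
$$\mathcal E(t):=1+\sum_\nu\int\zeta_\nu\,e^{2\tau\phi_\nu}\big(\A_\nu v(t)\big)^2 .$$
We claim that, for small $T$,
\begin{equation}\label{patch}
\|\F_\nu v(t)\|^2_{\Psi_\nu}\leq C\mathcal E(t).
\end{equation}
Only the set $B'_\nu\setminus\{\zeta_\nu=1\}$ needs attention, and there $\phi_\nu=\phi-\epsilon_0$. By compactness, it is enough to bound $e^{\tau(\phi-\epsilon_0)}\A_\nu v$ by $C\mathcal E^{1/2}$ near each $\rho\in\overline{B'_\nu}$.

If $\rho\notin\supp\phi$, this follows from \eqref{triv}. Otherwise $\rho$ has a neighbourhood $V$, contained in some $B^0_{\nu'}$, on which the oscillation of $\phi$ is at most $\epsilon_0/2$. Proposition \ref{P:chart} gives, near $\rho$,
$$e^{\tau(\phi-\epsilon_0)}\A_\nu v\leq Ch^{-C}\big(e^{-\tau\epsilon_0/2}\,\mathcal E^{1/2}+e^{\tau\max\phi-c/h}\big).$$
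This is at most $\mathcal E^{1/2}$ for small $T$, which proves \eqref{patch}.

\step{Step 4: Conclusion.}
Apply Proposition \ref{P:mult} to $h^2L$, and use \eqref{rep} and \eqref{patch}. For small $T$,
$$\mathcal E'=-2\sum_\nu\re\langle\zeta_\nu\F_\nu Lv,\F_\nu v\rangle_{\Psi_\nu}\leq\Big(2\kappa'\tau^2+\frac Ch\Big)\mathcal E\leq2\tau^2\mathcal E .$$
Since $\A_\nu v_0\leq Ce^{-c/h}$ on $B'_\nu$, we also have $\mathcal E(0)\leq2$. Choose $\nu$ with $\rho_0\in B_\nu^0$. By \eqref{mean}, for $t\leq T$,
$$\A_\nu v(t)(\rho_0)\leq Ch^{-n}e^{T\tau^2-\tau\ell_0}=Ch^{-n}e^{-\ell_0^2/4T}.$$
Proposition \ref{P:test} now yields
$$C_T(\omega)\geq c\,T^{C}\exp\Big(\frac{\ell_0^2}{4T}-\frac{C_1}{\sqrt T}\Big),$$
and the theorem follows.\fin

\section{Applications}\label{S:app}

\subsection{Proof of the corollaries}

Corollary \ref{C:iff} follows from Proposition \ref{P:leaves} and Theorems \ref{T:suff} and \ref{T:nec}. For its last sentence, note that every neighbourhood of a compact set contains the closure of a smaller one.

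\pf{Corollary \ref{C:ex}}
In statement 1 the structure is regular, and $\Sigma$ projects onto $M$. If $q=r$, every point of $\Sigma$ is nondegenerate, and Theorem \ref{T:sympl} applies.

Let $q<r$. In the proof of Proposition \ref{P:leaves}, the $g_i$ are the symbols of a local frame of the distribution. So the leaves have dimension $r-q\geq1$, and $\pi$ restricted to a leaf is an immersion. Each point of $\Sigma$ therefore has a neighbourhood whose leaves all pass over one compact piece of hypersurface of $M$. Dilations in $\xi$ permute the leaves, so finitely many pieces suffice for all of $\Sigma$. Every neighbourhood of their union satisfies (GCC). For rank three and step two, the Goh matrix of a frame is a nonzero skew-symmetric $3\times3$ matrix, so $q=2$.

For statement 2, let $\Gamma$ be a torsion-free cocompact lattice in $G=PSL_2(\R)$, and let $K=SU(N)$. By \cite{Kur}, the Lie algebra of $K$ is generated by two elements $X_4,X_5$, and $K$ has a dense subgroup with two generators. The surface group $\Gamma$ maps onto the free group of rank two. Hence there is a homomorphism $\Gamma\to K$ with dense image.

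Set $M:=\Gamma\backslash(G\times K)$, and let $X_1,X_2,X_3$ be a basis of the Lie algebra of $G$. These five left-invariant fields descend to $M$ and satisfy the bracket condition. Their rank is $5<\dim M$, and their step tends to infinity with $N$.

The symbols $a_1,a_2,a_3$ are characteristic Hamiltonians, because their Poisson brackets with the $a_j$ are linear combinations of $a_1,a_2,a_3$. Their flows carry any point of $\Sigma$ over a whole orbit of $G$. All these orbits are dense in $M$, so every $\omega$ satisfies (GCC).\fin

\subsection{Proof of Theorem \ref{T:inv}}

We reduce the estimate to observability through a Volterra equation, a classical device (see, for instance, \cite{GOT}). We may assume that $R(T_1)=1$. Choose $0<s<T_1-T_0$ with $s\|R'\|_\infty\leq1/2$.

On $[T_1-s,T_1]$, the function $v=\partial_tu$ is continuous with values in $L^2(M)$. It satisfies $v'+Lv=R'f$ and $v(T_1)=f-Lu(T_1)$. Define
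$$\mathcal K(t):=\int_{T_1-s}^te^{-(t-t')L}R'(t')\,dt',\qquad k:=(\mathrm{Id}-\mathcal K(T_1))^{-1}Lu(T_1).$$
Then $\|\mathcal K(t)\|\leq1/2$ and $\|k\|\leq2\|Lu(T_1)\|$. The function $w(\sigma):=(v-\mathcal Kk)(T_1-\sigma)$ solves, on $[0,s]$,
$$w'=Lw-r(\sigma)(f-k),\qquad w(0)=f-k,\qquad r(\sigma):=R'(T_1-\sigma).$$

Let $q\in C([0,s])$ solve $q=r+q*r$, where $*$ is convolution on the half-line, and put $y:=w+q*w$. On each eigenspace of $L$,
$$y'=Ly+(q-r-q*r)(f-k)=Ly,\qquad y(0)=f-k .$$
So $t\mapsto y(s-t)$ solves the homogeneous heat equation and has final value $f-k$. The operation $w\mapsto q*w$ acts on the time variable only. By Theorem \ref{T:suff},
$$\|f-k\|\leq C\|y\|_{L^2((0,s)\times\omega)}\leq C\|w\|_{L^2((0,s)\times\omega)}\leq C\big(\|\partial_tu\|_{L^2((T_0,T_1)\times\omega)}+\|k\|\big).$$
Together with the bound on $k$, this proves the theorem.\fin

\appendix
\section{Two facts on the FBI transform}

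\subsection{Proof of Proposition \ref{P:mult}}

For $z\in B$, write $x=\re z$, $\sigma=2\partial_z\Psi(z)$, $y_*=z+\sigma$ and $e_z(y)=e^{-(z-y)^2/2h}$. Then $|y_*-x|\leq C\delta$.

Integrate by parts in $\F Pv$. Derivatives of $\chi$ are supported away from $x$, so
$$\F Pv(z)=\int b(z,y,h)\,e_z(y)\,\chi v\,dy+O\big(e^{(\Phi_0(z)-c)/h}\|v\|\big),$$
where $b=q(y,i(z-y))+O(h)$ is analytic in $y$ and polynomial in $z$ and $h$. In particular, $b(z,y_*,h)=q(\rho_\Psi(z))+O(h)$.

\step{Step 1: Taylor expansion at $y_*$.}
Let $N=\lfloor\kappa/h\rfloor$, where $\kappa>0$ is small and fixed. Cauchy's inequalities give $C_1$, independent of $\kappa$ and $\delta$, such that
$$\Big|b-\sum_{|\alpha|<N}b_\alpha(z)(y-y_*)^\alpha\Big|\leq(C_1|y-y_*|)^N,\qquad|b_\alpha|\leq C_1^{|\alpha|+1}.$$
This holds for all $y\in\supp\chi$: when $|y-y_*|$ is not small, each term is bounded separately. Moreover,
$$e^{-|x-y|^2/2h}(C_1|y-y_*|)^N\leq\big(C_1(\sqrt\kappa+C\delta)\big)^N\leq e^{-N}$$
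for small $\kappa$ and $\delta$. We choose $\delta$ after $\kappa$, with $\delta<\min(c,\kappa)/2$. Then both remainders are $O(h\,e^{\Psi/h}\|v\|)$, and
$$\F Pv=\sum_{|\alpha|<N}b_\alpha m_\alpha+O\big(h\,e^{\Psi/h}\|v\|\big),\qquad m_\alpha(z):=\int(y-y_*)^\alpha e_z(y)\,\chi v\,dy .$$

\step{Step 2: The moments.}
Completing the square shows that $m_\alpha(z)=h^{|\alpha|}\partial_w^\alpha\Gamma_z(0)$, where
$$\Gamma_z(w):=\int e^{w\cdot(y-y_*)/h}e_z(y)\,\chi v\,dy=e^{(w^2/2-\sigma\cdot w)/h}\,\F v(z+w).$$
Since $\Psi(z+w)=\Psi(z)+\re(\sigma\cdot w)+O(|w|^2)$,
$$|\Gamma_z(w)|\,e^{-\Psi(z)/h}\leq e^{C|w|^2/h}\big(|\F v|\,e^{-\Psi/h}\big)(z+w).$$
Let $1\leq k=|\alpha|<N$. The ball $|w|\leq\sqrt{hk}$ has radius at most $\sqrt\kappa$, so $z+w$ stays in $B'$. Cauchy's inequality bounds $|m_\alpha(z)|e^{-\Psi(z)/h}$ by $(C_2\sqrt{hk})^k$ times the mean of $(|\F v|e^{-\Psi/h})(z+w)$ over this ball. Here $C_2$ is independent of $\kappa$ and $\delta$. Averaging is a contraction in $L^2$, so
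$$\|1_Bm_\alpha\|_\Psi\leq(C_2\sqrt{hk})^k\|\F v\|_\Psi .$$
If $C_1C_2\sqrt\kappa\leq1/4$, the terms with $|\alpha|\geq2$ have total norm at most
$$C\sum_{k\geq2}(k+1)^n\,hk\,4^{-k}\,\|\F v\|_\Psi\leq Ch\|\F v\|_\Psi .$$

\step{Step 3: Terms of order zero and one.}
We have $m_0=\F v$ and $b_0=q(\rho_\Psi)+O(h)$, which gives the main term. If $\alpha$ is the $j$-th unit multi-index, then $m_\alpha=(h\partial_{z_j}-\sigma_j)\F v$. As $G$ is holomorphic,
$$m_\alpha\overline G\,e^{-2\Psi/h}=h\,\partial_{z_j}\big(\F v\,\overline G\,e^{-2\Psi/h}\big).$$
The coefficient $b_\alpha$ is bounded in $C^1$, because $\Psi$ is bounded in $C^2$. One integration by parts gives
$$|\langle\zeta b_\alpha m_\alpha,G\rangle_\Psi|\leq Ch\|\zeta\|_{C^1}\|\F v\|_\Psi\|G\|_\Psi ,$$
and the proof is complete.\fin

\subsection{Proof of Proposition \ref{P:chart}}

We work in the first chart, and we may shrink $V$. Choose $r>0$ and $V'$ such that $V$ contains $\{|x-y_1|\leq r,\ |\xi-\xi_1|\leq r\}$ for every $\rho=(y_1,\xi_1)\in V'$. All the estimates below are uniform for $\rho\in V'$.

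Change variables in the integral defining $\widetilde\A v(\rho)$. Up to an error $O(e^{-c/h}\|v\|)$, it equals $|\int\chi v\,\overline g\,dy|$, with $g=\chi_1Je^{i\varphi/h}$. Here $\chi_1$ is a cut-off function equal to $1$ near $y_1$, the Jacobian $J$ and the phase $\varphi$ are analytic, and
$$\varphi'(y_1)=\xi_1,\qquad\im\varphi(y)\geq c|y-y_1|^2\quad\text{for real }y\in\supp\chi_1 .$$
Let $\F^0$ be the transform without cut-off, and put $\hat g:=e^{-\Phi_0/h}\F^0g$. By Plancherel's theorem, $e^{-\Phi_0/h}\F^0$ is $c_nh^{3n/4}$ times an isometry from $L^2(\R^n)$ into $L^2(\R^{2n})$. Therefore
$$\Big|\int\chi v\,\overline g\,dy\Big|\leq Ch^{-C}\big(\|\A v\|_{L^2(V)}+\|v\|\,\|\hat g\|_{L^2(\R^{2n}\setminus V)}\big).$$
It remains to show that the last norm is $O(e^{-c/h})$. We have
$$\hat g(x,\xi)=\int\chi_1Je^{i\Theta/h}dy,\qquad\Theta(y):=\varphi(y)+\xi\cdot(x-y)+\tfrac i2(x-y)^2 .$$
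The Gaussian factor and integration by parts give $|\hat g|\leq C_N(1+|x|+|\xi|)^{-N}$ for every $N$. Taking a geometric mean, we see that it suffices to prove $|\hat g|\leq Ce^{-c/h}$ outside $V$.

If $|x-y_1|\geq r$, this holds because $\im\Theta\geq c$. Otherwise $|\xi-\xi_1|\geq r$, and we put $\nu:=(\xi_1-\xi)/|\xi_1-\xi|$. Then $\nu\cdot\re\Theta'(y)\geq r/2$ in a fixed ball around $y_1$ on which $\chi_1=1$. Take a cut-off function $0\leq\chi_2\leq1$ supported in this ball and equal to $1$ near $y_1$. Move the contour to $y+i\epsilon\chi_2(y)\nu$. On the new contour,
$$\im\Theta\geq c|y-y_1|^2+\epsilon\chi_2r/2-C\epsilon^2\chi_2^2 ,$$
which is bounded below by a positive constant when $\epsilon$ is small and fixed.\fin

\end{document}
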